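\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[left=2.8cm,top=2.8cm,right=2.8cm,bottom=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Open Problem}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title{Only regular graphs attain the Ramanujan bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\kappa(G)=\lambda_n/\lambda_2$ be the ratio of the extreme nontrivial Laplacian eigenvalues of a weighted graph $G$ on $n$ vertices, and let $\kappa_d=\frac{d+2\sqrt{d-1}}{d-2\sqrt{d-1}}$. Batson, Spielman, and Srivastava conjectured that average degree at most $d$ forces $\kappa(G)\ge\kappa_d-o(1)$.

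We prove the conjecture for every real $d\ge3$ and describe the case of equality: $d$ must be an integer and, apart from $o(n)$ edges, $G$ must be $d$-regular, of large girth, and with asymptotically equal weights. The inequality is already false for $d=8/3$. We find a replacement for it on the whole interval $2<d<3$. As $d\to2$, the best possible ratio has order $1/(d-2)$ rather than $1/(d-2)^2$, and we determine the constant to within one percent. The proofs apply the discharging method to a fire that starts at a random vertex.
\end{abstract}

\maketitle

\section{Introduction}

Let $G=(V,E,w)$ be a simple graph on $n\ge2$ vertices with positive edge weights. The \emph{degree} of a vertex is its number of neighbours, so the average degree is $2|E|/n$ whatever the weights are. The \emph{Laplacian} $L$ is the symmetric matrix of the quadratic form
$$
Q(f)=\sum_{uv\in E}w_{uv}|f_u-f_v|^2 .
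$$
Write $0=\lambda_1\le\lambda_2\le\dots\le\lambda_n$ for its eigenvalues and put $\kappa(G)=\lambda_n/\lambda_2$, which is infinite if $G$ is disconnected. This ratio measures how well $G$ approximates the complete graph as a spectral sparsifier. For example, with unit weights a clique has ratio $1$ and a star has ratio $n$. A non-bipartite $d$-regular Ramanujan graph has ratio at most
$$
\kappa_d=\frac{d+2\sqrt{d-1}}{d-2\sqrt{d-1}},
$$
and the Alon--Boppana argument~\cite{Nilli} shows that large unweighted $d$-regular graphs cannot do asymptotically better.

\bigskip

Can irregular degrees and unequal weights help? Batson, Spielman, and Srivastava~\cite{BSS} conjectured in 2008 that they cannot: average degree $d$ should imply $\kappa(G)\ge\kappa_d-o(1)$. They proved the lower bound $1+2/\sqrt d-O(\sqrt d/n)$, to be compared with $\kappa_d=1+4/\sqrt d+O(1/d)$. Srivastava and Trevisan obtained the constant $4$ in the absence of short cycles.

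\begin{theorem}[\cite{ST}]
If a weighted graph $G$ has $n$ vertices, average degree $d$, and girth at least $2d^{1/8}+1$, then $\kappa(G)\ge1+4/\sqrt d-O(d^{-5/8})-O(1/n)$.
\end{theorem}

Chen, Shi, and Trevisan~\cite{CST} reached the same constant, as $d\to\infty$, when all weighted degrees are equal or when few vertices lie on short odd cycles. Polyanskii and Sadykov~\cite{PS} also proved an Alon--Boppana bound for graphs with equal weighted degrees. Small degrees are delicate: Ma, Tang, Wang, and Zheng~\cite{MTWZ} recently showed that the conjecture is false for infinitely many rational $d>2$, even for unweighted graphs.

\bigskip

Our first result proves the conjecture for all $d\ge3$. Nothing is assumed about the weights, the individual degrees, or the cycles.

\begin{theorem}\label{thm:bound}
For every real $d\ge3$ there is a constant $C$ such that every weighted graph $G$ with $n\ge2$ vertices and average degree at most $d$ satisfies
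$$
\kappa(G)\ge\kappa_d-\frac{C}{\sqrt{\log n}} .
$$
\end{theorem}

For instance, let $M$ be a symmetric doubly stochastic $n\times n$ matrix with at most $dn$ nonzero entries off the diagonal. Applying the theorem to $L=I-M$, we see that $M$ has a nontrivial eigenvalue of modulus at least $2\sqrt{d-1}/d-o(1)$. This is the exact form of the bound $(2-o(1))/\sqrt d$ from~\cite{CST}.

To discuss sharpness, define
$$
K(d)=\liminf_{n\to\infty}\ \inf_G\kappa(G),
$$
where $G$ ranges over weighted graphs with $n$ vertices and average degree at most $d$. Friedman~\cite{Friedman} proved that, for a fixed integer $d\ge3$, all nontrivial adjacency eigenvalues of a random $d$-regular graph have modulus at most $2\sqrt{d-1}+o(1)$ with probability tending to one. Hence $K(d)=\kappa_d$ for every integer $d\ge3$. Our second result says that every optimal graph looks like these examples.

\begin{theorem}\label{thm:rigid}
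Let $d\ge3$. Consider a sequence of weighted graphs $G$ with $n\to\infty$ vertices, average degree at most $d$, and $\kappa(G)\to\kappa_d$. Then $d$ is an integer. Moreover, after the weights of each graph are multiplied by a suitable common factor,
\begin{enumerate}
\item all but $o(n)$ vertices have degree $d$;
\item one can delete $o(n)$ edges so that all remaining weights are $1+o(1)$, uniformly, and the girth tends to infinity;
\item $\lambda_2\to d-2\sqrt{d-1}$ and $\lambda_n\to d+2\sqrt{d-1}$.
\end{enumerate}
In particular, $K(d)>\kappa_d$ for every non-integer $d>3$.
\end{theorem}

Ab\'ert, Glasner, and Vir\'ag~\cite{AGV} proved that regular Ramanujan graphs have few short cycles. In Theorem~\ref{thm:rigid}, regularity and equality of the weights are conclusions as well. That minimizers of $\kappa$ tend to be nearly regular with long cycles was observed numerically by Donetti, Hurtado, and Mu\~noz~\cite{DHM}.

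Below degree $3$ it can pay to attach leaves to a denser random graph, and the bound takes a different form.

\begin{theorem}\label{thm:small}
Let $2<d<3$ and $x=\frac12\big(3+\sqrt{13-4d}\big)$. Then
$$
\frac{(x^{3/2}+2x-1)^2}{(x-1)(d-2)}\le K(d)\le(12+6\sqrt3)\left\lceil\frac2{d-2}\right\rceil .
$$
Furthermore, $K(8/3)<\kappa_{8/3}$.
\end{theorem}

The lower bound tends to $\kappa_3$ as $d\to3$. As $d\to2$, all limit points of $(d-2)K(d)$ lie between $22+10\sqrt5\approx44.36$ and $24+12\sqrt3\approx44.78$, whereas $\kappa_d\sim16/(d-2)^2$.

\bigskip

The proof shares its use of discharging with Pra\l{}at's work on the firefighter problem~\cite{Pralat}, which builds on~\cite{WFW}. There a fire starts at a uniformly random vertex, discharging converts the bound on the average degree into local control of the fire, and random graphs with prescribed degrees provide the matching examples. Our argument has similar steps, with a fire that spreads like heat. The charge of a vertex is its degree times its temperature, and it moves to the cooler end of each edge. Our test functions descend from those of~\cite{Nilli} and~\cite{ST}. In particular, a random root, square roots of walk probabilities, and alternating signs all appear in~\cite{ST}. The new point is a choice of test functions in which both irregularity and odd cycles are paid for, vertex by vertex, out of the final charge.

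\section{Sparse graphs do not beat the Ramanujan bound}\label{sec:bound}

This section proves Theorem~\ref{thm:bound} and the lower bound of Theorem~\ref{thm:small} together. Fix $d>2$, and put $q=d-1$ and $s=\sqrt q$. With $x$ as in Theorem~\ref{thm:small}, let
\begin{align*}
\gamma&=\frac{2s}{q+1}, & c&=\frac{q-1}{s^3(q+1)} &&\text{if } d\ge3,\\
\gamma&=\frac{x^{3/2}}{2x-1}, & c&=\frac{x-1}{\gamma(2x-1)^2} &&\text{if } d<3.
\end{align*}
In the second case $x>2$ and $q=x(3-x)$, which gives
\begin{equation}\label{eq:gamma}
1-\gamma^2=\frac{(x-1)(q-1)}{(2x-1)^2}=\gamma c(q-1)\qquad(d<3).
\end{equation}
Thus $0<\gamma<1$, and in both cases the bound that we want is $\kappa_*=\frac{1+\gamma}{1-\gamma}$. We also put
$$
\Phi(a,b)=\gamma(a^2+b^2)-2ab .
$$

Let $G$ have average degree $\bar d\le d$. We may assume that $n$ is large and that $\kappa(G)\le2\kappa_*$; in particular, $G$ is connected. Scale the weights so that $\lambda_n=1$. Then $\lambda_2\ge1/(2\kappa_*)$. Constants in $O(\cdot)$ depend only on $d$.

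\bigskip

Let $\eps=(\log n)^{-1/2}$ and $H=\eps(L+\eps I)^{-1}$. The fire starts at a uniformly random \emph{root} $o$, and the \emph{temperature} of a vertex $v$ is $h_v=H_{ov}$. The symbol $\E$ denotes the average over $o$.

\begin{lemma}\label{lem:fire}
The matrix $H$ is symmetric, its entries are positive, and its rows sum to $1$. Moreover,
\begin{itemize}
\item[(a)] $\sum_uw_{uv}(h_u-h_v)=\eps h_v$ for every $v\ne o$;
\item[(b)] $h_o=O(\eps)$;
\item[(c)] $\E\big(\sum_v\sqrt{h_v}\big)^2=O(\eps n)$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $L_{vv}\le\lambda_n=1$, the matrix $P=I-L$ is symmetric and stochastic, and $H=\sum_{k\ge0}\eps(1+\eps)^{-k-1}P^k$. This gives the first assertion. Part (a) is a coordinate of $(L+\eps I)H=\eps I$. The spectral decomposition gives $H_{oo}\le1/n+\eps/\lambda_2$, which is (b).

For (c), let $(X_k)$ be the Markov chain with matrix $P$ and $X_0=o$. Given $o$, the vector $h$ is the law of $X_T$, where $T$ is an independent geometric variable of mean $1/\eps$. Each $X_k$ is uniform on $V$, so by Jensen's inequality each step has conditional entropy at most $\log(d+1)$. The entropy of $T$ is $O(1/\eps)$. The chain rule for entropy therefore gives $\E\sum_vh_v\log(1/h_v)=O(1/\eps)$. Let $m$ be the sum of those $h_v$ that are smaller than $n^{-1/2}$. It follows that $\E m=O(1/(\eps\log n))=O(\eps)$. These vertices contribute at most $\sqrt{nm}$ to $\sum_v\sqrt{h_v}$, and the others contribute at most $n^{1/4}$.
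\end{proof}

Order the vertices by non-increasing temperature, breaking ties arbitrarily. The \emph{parents} of $v$ are its neighbours that come before it. By Lemma~\ref{lem:fire}(a), each $v\ne o$ has a strictly hotter neighbour. So the root comes first, and every other vertex has a parent. For a parent $u$ of $v$, put $y_{uv}=\sqrt{h_u/h_v}\ge1$.

Here is the discharging rule. Vertex $v$ starts with charge $h_v\deg(v)$ and puts $h_v$ on each incident edge. Every edge then passes its charge to its later end. The final charge of $v$ is $h_v(N_v+1)$, where
$$
N_v=-1+\sum_{u\text{ a parent of }v}(y_{uv}^2+1).
$$
The total charge is preserved and $\E h_v=1/n$, so
\begin{equation}\label{eq:charge}
\E\sum_vh_v(N_v-q)=\bar d-d\le0 .
\end{equation}

\bigskip

Next we build test functions for a fixed root. A \emph{labelling} gives each vertex $v$ two numbers $a_v,b_v$, with $0\le a_v\le b_v$ and $1\le b_v\le2$, and a unit vector $\sigma_v$ in a real Hilbert space. We require $(a_o,b_o)=(0,1)$. For a parent $u$ of $v$, let
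$$
t_{uv}=y_{uv}\frac{b_v}{b_u},\qquad\psi_{uv}=\frac{1-\langle\sigma_u,\sigma_v\rangle}2\in[0,1].
$$
The labelling is \emph{admissible} if every such pair satisfies
\begin{equation}\label{eq:adm}
t_{uv}\ge1\qquad\text{and}\qquad a_v(t_{uv}-1)\le\psi_{uv}(b_v-a_v).
\end{equation}
Observe that the weights do not appear in this condition. The test functions are
$$
f_v=\sqrt{h_v}\,(b_v+a_v),\qquad g_v=\sqrt{h_v}\,(b_v-a_v)\,\sigma_v .
$$

\begin{lemma}\label{lem:energy}
For an admissible labelling, $Q(f)\le Q(g)$.
\end{lemma}

\begin{proof}
Expanding the squares gives the standard ground state identity, valid for scalar or vector valued $F$:
$$
Q(hF)=\sum_{uv\in E}w_{uv}h_uh_v|F_u-F_v|^2+\sum_vh_v(Lh)_v|F_v|^2 .
$$
Put $\alpha_v=a_v/\sqrt{h_v}$ and $\beta_v=b_v/\sqrt{h_v}$. We apply the identity to $F=\beta+\alpha$ and to $F=(\beta-\alpha)\sigma$, and subtract:
$$
Q(f)-Q(g)=4\sum_{uv\in E}w_{uv}h_uh_vZ_{uv}+4\sum_vh_v(Lh)_v\alpha_v\beta_v,
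$$
where
$$
Z_{uv}=(\beta_v-\beta_u)(\alpha_v-\alpha_u)-\psi_{uv}(\beta_u-\alpha_u)(\beta_v-\alpha_v).
$$
The sum over vertices is non-positive, because $\alpha_o=0$ and $(Lh)_v=-\eps h_v$ for $v\ne o$.

Let $u$ be a parent of $v$, so that $\beta_v=t_{uv}\beta_u$. The expression $Z_{uv}$ is affine in $\alpha_u\in[0,\beta_u]$, and we check the two endpoints. At $\alpha_u=0$, the inequality $Z_{uv}\le0$ is the second condition in~\eqref{eq:adm}. At $\alpha_u=\beta_u$ we have $Z_{uv}=(\beta_v-\beta_u)(\alpha_v-\beta_u)$. Since $\psi_{uv}\le1$, condition~\eqref{eq:adm} gives $\alpha_v\le\beta_v/t_{uv}=\beta_u\le\beta_v$, so again $Z_{uv}\le0$.
\end{proof}

On a tree one could take $\sigma_v=\pm1$ according to the parity of the distance to the root. In general, the parents of a vertex may ask for opposite signs. The next lemma splits the loss between them.

\begin{lemma}\label{lem:signs}
Suppose that each parent $u$ of each vertex $v$ has a demand $p_{uv}\in[0,1]$, and that $p_{uv}+p_{u'v}\le1$ for distinct parents $u,u'$ of $v$. Then there are unit vectors $\xi_v$ with $(1-\langle\xi_u,\xi_v\rangle)/2\ge p_{uv}$ whenever $u$ is a parent of $v$.
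\end{lemma}

\begin{proof}
Choose random signs $\xi_v$ in the order of the vertices. Given the earlier signs, let $p$ be the largest demand of a parent of $v$ with sign $+1$, or $0$ if there is none. Set $\xi_v=-1$ with probability $p$, and $\xi_v=1$ otherwise. A parent with sign $-1$ has demand at most $1-p$. Hence $\Prob(\xi_u\ne\xi_v)\ge p_{uv}$ for every parent $u$. Now regard the signs as unit vectors in $L^2$ of this probability space.
\end{proof}

For $q\le3$ these signs are enough, thanks to the following inequalities. The proofs of this lemma and of the next two are elementary calculations, given in full in the Appendix.

\begin{lemma}\label{lem:low}
Let $1<q\le3$ and $B=\min\{1/\gamma,\,3/\sqrt8\}$.
\begin{itemize}
\item[(a)] For $y\ge1$ we have $c(y^2-q)-\Phi\big(1/y,\max\{1,B/y\}\big)\ge0$.
\item[(b)] For $z\ge B$ we have $c\big(\frac{(z+1)^2}{2B^2}+1-q\big)-\Phi(B/z,B)\ge0$.
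\end{itemize}
If $q\ge2$, then the expression in (b) is bounded away from zero, and so is the expression in (a) on the range $y^2\ge q+\eta$, for each $\eta>0$.
\end{lemma}

For $q>3$ we mix the signs with a vector that depends only on the temperature, and that reverses its direction when the temperature drops by a factor of $q$. For $y,R\ge1$, put
\begin{gather*}
\theta=\frac{(s-1)^2(q-1)}{q(q+1)},\qquad e(y)=\min\Big\{\theta,\frac{(s-y)^2}q\Big\},\\
\omega(R)=\frac{\max\{2s-R,0\}}q,\qquad\mu(R)=\frac{\omega(R)}{1-\omega(R)} .
\end{gather*}
Note that $0<\theta<1$, $e(1)=\theta$, $\omega(R)<1$, and that $\mu$ is continuous and non-increasing.

\begin{lemma}\label{lem:curve}
Let $q>3$. There are unit vectors $r(t)$, $t\in\R$, in a real Hilbert space such that $\theta\big(1+\langle r(t),r(t+\log y)\rangle\big)/2\le e(y)$ for all $t\in\R$ and $y\ge1$.
\end{lemma}

\begin{lemma}\label{lem:high}
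Let $q>3$.
\begin{itemize}
\item[(a)] For $y\ge1$ we have $\mu(y)(y-1)\le1-e(y)$.
\item[(b)] For $y_1,y_2\ge1$ and $R=\sqrt{y_1^2+y_2^2+1}$ we have
$$
\mu(R)(y_1+y_2-2)<1+\theta-e(y_1)-e(y_2).
$$
\end{itemize}
\end{lemma}

We can now show that each vertex pays for its label out of its final charge.

\begin{lemma}\label{lem:key}
For every root there is an admissible labelling such that
$$
\Delta_v:=c(N_v-q)-\Phi(a_v,b_v)\ge0\qquad\text{for all }v\ne o .
$$
If $d\ge3$, then for each $\eta>0$ there is also $\delta=\delta(d,\eta)>0$ such that $\Delta_v\ge\delta$ whenever $v$ has at least two parents or $N_v\ge q+\eta$.
\end{lemma}

\begin{proof}
\emph{Case 1: $q\le3$}. We keep every $b_v$ in $[1,B]$, and take $\sigma_v=\xi_v$ from Lemma~\ref{lem:signs} with the demands specified below.

Suppose that $v$ has a single parent $u$, and let $y=y_{uv}$, so that $N_v=y^2$. Put $a_v=1/y$, $b_v=\max\{1,B/y\}$ and $p_{uv}=1$. Since $yb_v\ge B\ge b_u\ge1$, we have $1\le t_{uv}\le yb_v$. This gives~\eqref{eq:adm}, and Lemma~\ref{lem:low}(a) gives the claims about $\Delta_v$.

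Suppose that $v$ has several parents, and let $y_1,y_2$ be the two largest of the numbers $y_{uv}$. Put
$$
z=B(y_1+y_2)-1>B,\qquad a_v=\frac Bz,\qquad b_v=B,\qquad p_{uv}=\frac{By_{uv}-1}{z-1}.
$$
Any two demands add up to at most $1$, and~\eqref{eq:adm} follows from $1\le t_{uv}\le By_{uv}$. Finally, $N_v\ge y_1^2+y_2^2+1\ge\frac{(z+1)^2}{2B^2}+1$, so Lemma~\ref{lem:low}(b) applies.

\emph{Case 2: $q>3$}. By compactness, there is $\tau=\tau(d)>0$ such that Lemma~\ref{lem:high}(b) remains true for $y_1,y_2\in[1,2s]$ with $\mu(R)+\tau$ in place of $\mu(R)$. For $v\ne o$, write $R_v=\sqrt{N_v}$. Let $\mu_v=\mu(R_v)+\tau$ if $v$ has several parents and $R_v\le2s$, and let $\mu_v=\mu(R_v)$ otherwise. Put
$$
a_v=\frac{\mu_v}{1+\mu_v},\qquad b_v=1,\qquad p_{uv}=\frac{\max\{0,\ \mu_v(y_{uv}-1)+e(y_{uv})-\theta\}}{1-\theta}.
$$
If $v$ has one parent, its demand is at most $1$ by Lemma~\ref{lem:high}(a). If $v$ has several parents, we use Lemma~\ref{lem:high}(b), the monotonicity of $\mu$, and the choice of $\tau$. The pair $(y_{uv},1)$ shows that each demand is at most $1$. The pair $(y_{uv},y_{u'v})$ shows that two positive demands add up to at most $1$. So Lemma~\ref{lem:signs} provides vectors $\xi_v$, and we set
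$$
\sigma_v=\sqrt\theta\;r\big(\tfrac12\log h_v\big)\oplus\sqrt{1-\theta}\;\xi_v .
$$
By Lemma~\ref{lem:curve}, $\psi_{uv}\ge\theta-e(y_{uv})+(1-\theta)p_{uv}\ge\mu_v(y_{uv}-1)$. As $t_{uv}=y_{uv}$, this is~\eqref{eq:adm}.

To estimate $\Delta_v$, let $\rho=\min\{R_v/s,2\}-1$, so that $\omega(R_v)=(1-\rho)/s$. Then
$$
N_v-q\ge q(2\rho+\rho^2)\qquad\text{and}\qquad\Phi(\omega(R_v),1)=cq\Big(2\rho+\frac{2\rho^2}{q-1}\Big).
$$
The derivative of $\Phi(\cdot,1)$ on $[0,1]$ is at most $-2(1-\gamma)$, and $a_v\ge\omega(R_v)$. Hence
$$
\Delta_v\ge cq\,\frac{q-3}{q-1}\,\rho^2+2(1-\gamma)\big(a_v-\omega(R_v)\big)\ge0 .
$$
The first term is bounded away from zero if $N_v\ge q+\eta$ or $R_v>2s$. The second is bounded away from zero if $v$ has several parents and $R_v\le2s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bound} and of the lower bound in Theorem~\ref{thm:small}]
For each root, take the labelling of Lemma~\ref{lem:key}, and put
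$$
S=c(d-\bar d)+\E\sum_{v\ne o}h_v\Delta_v\ge0 .
$$
By~\eqref{eq:charge} and Lemma~\ref{lem:fire}(b),
\begin{equation}\label{eq:norms}
(1+\gamma)\E\|g\|^2-(1-\gamma)\E\|f\|^2=2\E\sum_vh_v\Phi(a_v,b_v)=-2S+O(\eps).
\end{equation}
By Lemma~\ref{lem:energy} and the Rayleigh principle, applied to $f$ and to each coordinate of $g$,
$$
\lambda_2\Big(\|f\|^2-\frac1n\Big(\sum_vf_v\Big)^2\Big)\le Q(f)\le Q(g)\le\lambda_n\|g\|^2 .
$$
We have $\sqrt{h_v}\le f_v\le4\sqrt{h_v}$. So $1\le\|f\|^2\le16$, and Lemma~\ref{lem:fire}(c) gives $\E\|f\|^2\le\kappa(G)\E\|g\|^2+O(\eps)$. Substituting~\eqref{eq:norms}, we obtain
\begin{equation}\label{eq:master}
0\le S\le\frac{2\kappa(G)}{1+\gamma}\,S\le\Big(\frac{\kappa(G)}{\kappa_*}-1\Big)\E\|f\|^2+O(\eps).
\end{equation}
Therefore $\kappa(G)\ge\kappa_*-O(\eps)$.
\end{proof}

\section{Optimal graphs are regular}

If the bound is attained, then almost no charge is wasted. We show that this forces the temperature to behave as it does on the $d$-regular tree.

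\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
We keep the notation and the normalization of Section~\ref{sec:bound}. By~\eqref{eq:master}, $S=o(1)$. Let $\pi$ be the probability measure that gives the pair $(o,v)$ mass $H_{ov}/n$. Then $\pi(v=o)=o(1)$. Since $\bar d=d-o(1)$, identity~\eqref{eq:charge} gives $\E_\pi(N_v-q)=o(1)$.

Fix $\eta>0$. By Lemma~\ref{lem:key}, the event that $v$ has several parents or $N_v\ge q+\eta$ has probability at most $S/\delta=o(1)$. As $c(N_v-q)\le\Delta_v+O(1)$ for $v\ne o$, we get $\E_\pi\max\{N_v-q,0\}\le\eta+o(1)$. This holds for every $\eta$, so $\E_\pi|N_v-q|=o(1)$.

Now let $\eta=\eta(n)$ tend to zero slowly enough. Call $v$ \emph{typical} for the root $o$ if it has exactly one parent $u$, and $N_v=h_u/h_v$ is within $\eta$ of $q$. Then
\begin{equation}\label{eq:typical}
\pi(v\text{ is not typical})=o(1),\qquad\E_\pi\big[(N_v+1)\mathbf 1_{v\text{ is not typical}}\big]=o(1).
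\end{equation}
Let $\B_v$ be the set of roots for which $v$ is not typical. For an edge $uv$, let $\B_{uv}$ be the set of roots for which its later end is not typical. Each vertex $v$ defines a probability measure on roots by $\nu_v(\{o\})=H_{ov}$. By the discharging rule, \eqref{eq:typical} says that
$$
\sum_v\nu_v(\B_v)=o(n),\qquad\sum_{uv\in E}(\nu_u+\nu_v)(\B_{uv})=o(n).
$$
Call $v$ \emph{good} if $\nu_v(\B_v)\le\zeta$ and $(\nu_u+\nu_v)(\B_{uv})\le\zeta$ for every neighbour $u$. By Markov's inequality, we can choose $\zeta=o(1)$ so that all but $o(n)$ vertices are good. The estimates below are uniform over good vertices.

\emph{Degrees}. For an edge $uv$, let $\A_{uv}$ be the set of roots for which $v$ is typical and has parent $u$. The sets $\A_{uv}$, $\A_{vu}$ and $\B_{uv}$ partition $V$. If $v$ is good, then computing the total masses of $\nu_v$ and $\nu_u$ gives
$$
\nu_v(\A_{uv})+q\,\nu_u(\A_{vu})=1+o(1),\qquad q\,\nu_v(\A_{uv})+\nu_u(\A_{vu})=1+o(1).
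$$
Hence $\nu_v(\A_{uv})=1/d+o(1)$. As $u$ runs over the neighbours of $v$, the sets $\A_{uv}$ partition $V\setminus\B_v$. It follows that $\deg(v)=d+o(1)$. So $d$ is an integer, and for large $n$ every good vertex has degree $d$. This proves (i). Since $\bar d\le d$, the degrees of the other vertices add up to $o(n)$. Thus the graph $G'$ induced by the good vertices contains all but $o(n)$ edges.

\emph{Cycles}. For an edge $uv$ of $G'$ and any set $U$ of roots, $\nu_u(U)\le d\,\nu_v(U)+\zeta$, because $H_{ou}\le dH_{ov}$ for $o\notin\B_{uv}$. Let $v_0$ lie on a cycle of length $k$ in $G'$. Iterating this inequality, we find that $\nu_{v_0}(\B_{uv})\le d^{k+1}\zeta$ for each edge $uv$ of the cycle. For every root, the last vertex of the cycle in our order has at least two parents. So these $k$ sets cover $V$, and $1\le kd^{k+1}\zeta$. Therefore the girth of $G'$ tends to infinity.

\emph{Weights}. Let $W_v=L_{vv}\le1$ be the weighted degree of $v$. Let $v$ be good and let $u$ be a neighbour. Since $\nu_v(\A_{uv})>d\zeta$, some root in $\A_{uv}$ lies in none of the sets $\B_{u'v}$. For this root, $h_u/h_v=q+o(1)$, while $h_{u'}/h_v=1/q+o(1)$ for all other neighbours $u'$. Lemma~\ref{lem:fire}(a) becomes
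$$
(q-1)w_{uv}-(1-1/q)(W_v-w_{uv})=o(1),
$$
that is, $w_{uv}=W_v/d+o(1)$. In particular, $W_u-W_v=o(1)$ on the edges of $G'$, and so $Q(W)=o(n)$. The mean $\overline W$ of $W$ is at least $\lambda_2(n-1)/n$, and $\sum_v(W_v-\overline W)^2\le Q(W)/\lambda_2=o(n)$. Hence $W_v=(1+o(1))\overline W$ outside a set of $o(n)$ vertices. Remove the edges of $G'$ at these vertices, and multiply all weights by $d/\overline W$. This proves (ii).

\emph{Eigenvalues}. For each fixed $k$, parts (i) and (ii) provide a ball of radius $k$ in $G$ which is a copy of a ball in the $d$-regular tree and has weights $1+o(1)$. The Laplacian of that tree has spectrum $[d-2s,d+2s]$, by Kesten~\cite{Kesten}. Both endpoints are approached by Rayleigh quotients of finitely supported functions. Copy these functions to $G$, where their projections on the constants have norm $o(1)$. We get $\lambda_2\le d-2s+o(1)$ and $\lambda_n\ge d+2s-o(1)$. Since $\lambda_n/\lambda_2\to\kappa_d$, part (iii) follows.
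\end{proof}

\section{Leaves help below degree three}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:small}]
By Friedman's theorem, there are arbitrarily large $4$-regular graphs $G_0$ whose nontrivial Laplacian eigenvalues lie in $[t_--o(1),t_++o(1)]$, where $t_\pm=4\pm2\sqrt3$. Fix an integer $m\ge2$. Form $G$ by attaching $m-1$ leaves to each vertex of $G_0$, using edges of weight $w$. The average degree of $G$ is $2+2/m$.

Functions that vanish on $G_0$ and sum to zero on each group of leaves have eigenvalue $w$. On the orthogonal complement, each Laplacian eigenvalue $t$ of $G_0$ gives a block
$$
\begin{pmatrix}t+(m-1)w&-w\sqrt{m-1}\\-w\sqrt{m-1}&w\end{pmatrix}.
$$
Its eigenvalues $\lambda^-(t)\le w\le\lambda^+(t)$ are the roots of $\lambda^2-(t+mw)\lambda+tw$, and both are non-decreasing in $t$. The trivial eigenvalue of $G$ is $\lambda^-(0)$. Consequently,
$$
K(2+2/m)\le\frac{\lambda^+(t_+)}{\lambda^-(t_-)}\le\frac{(t_++mw)(t_-+mw)}{t_-w}.
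$$
For $w=2/m$, the right-hand side equals $(12+6\sqrt3)m$. Since $K$ is non-increasing, the choice $m=\lceil2/(d-2)\rceil$ gives the general bound. For $m=3$ and $w=1$ we have $\lambda^+(t_+)<9.7$ and $\lambda^-(t_-)>0.158$. Thus $K(8/3)<61.4$, while $\kappa_{8/3}=31+8\sqrt{15}>61.9$.
\end{proof}

\section{Open Problems}

Our results do not give the exact value of $K(d)$ for any non-integer $d>2$. Two questions about the interval $(2,3)$ seem the most approachable.

\begin{problem}
Find the infimum $d^*$ of the numbers $d_0>2$ such that $K(d)\ge\kappa_d$ for all $d\ge d_0$.
\end{problem}

Theorems~\ref{thm:bound} and~\ref{thm:small} give $8/3\le d^*\le3$.

\begin{problem}
Does $(d-2)K(d)$ tend to $24+12\sqrt3$ as $d\to2$?
\end{problem}

A positive answer would make random $4$-regular graphs with leaves asymptotically optimal among the sparsest graphs.

\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:low}]
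Write
$$
\varphi(z)=\Phi(1/z,1)=\gamma-\frac1\gamma+\frac1\gamma\Big(1-\frac\gamma z\Big)^2,
$$
so that $\Phi(B/z,B)=B^2\varphi(z)$.

\emph{Case 1: $q<2$}. The function $x^{3/2}/(2x-1)$ increases for $x\ge2$, so $\gamma>\sqrt8/3$ and $B=1/\gamma$. By~\eqref{eq:gamma}, $\gamma-1/\gamma=-c(q-1)$. For $1\le y\le B$, the expression in (a) equals
$$
c(y^2-q)+\frac{c(q-1)}{y^2}=\frac{c(y^2-1)(y^2-q+1)}{y^2}\ge0 .
$$
For $y\ge B$ it equals
$$
c(y^2-1)-\frac1\gamma\Big(1-\frac\gamma y\Big)^2=\frac{(y-\sqrt x)^2\big[(x-1)(y^2+2y\sqrt x)-x^2\big]}{\gamma(2x-1)^2y^2}.
$$
We have just seen that this is non-negative at $y=B<\sqrt x$. The square bracket increases with $y$, so (a) follows.

For (b), we have $0\le1-\gamma/z\le(z+1)/5$, because $z^2-4z+5\gamma\ge0$. Hence $B^2\varphi(z)\le-c(q-1)+(z+1)^2/(25\gamma^3)$, and it is enough to have $c\gamma^5\ge2/25$. Now $c\gamma^5=x^6(x-1)/(2x-1)^6$, whose derivative has the sign of $(2x-3)(x-2)$. So $c\gamma^5\ge64/729>2/25$.

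\emph{Case 2: $2\le q\le3$}. Here $B=3/\sqrt8$. Both $\gamma$ and $c$ decrease with $q$ on this range, so $\gamma\ge\sqrt3/2>5/6$ and $c\ge1/(6\sqrt3)>0.096$. We use the identity
\begin{equation}\label{eq:tangent}
c(z^2-q)-\varphi(z)=\frac{(z-s)^2\big[(q-1)(z^2+2sz)-2q\big]}{s^3(q+1)z^2}.
\end{equation}
For $z\ge B$ the square bracket is positive, since $z^2+2sz\ge9/8+3>2q/(q-1)$. This proves (a) for $y\ge B$, together with the claim about $y^2\ge q+\eta$.

For $y<B$, the expression in (a), multiplied by $y^2$, is
$$
2B-\frac{17\gamma}8-cy^2(q-y^2)\ge2B-\frac{17\gamma}8-\frac{cq^2}4=2B-\frac{\gamma(q+16)}8 .
$$
This is non-negative because $q(q+16)^2-72(q+1)^2=(q-2)(q^2-38q+36)\le0$.

The expression in (b) is $F(z)=c\big(\frac49(z+1)^2+1-q\big)-\frac98\varphi(z)$. For $B\le z\le7/3$, identity~\eqref{eq:tangent} and $q\ge2$ give
$$
\frac{F(z)}c\ge\frac49(z+1)^2+\frac54-\frac98z^2>\frac1{20};
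$$
the quadratic is concave, so it suffices to check $z=1$ and $z=7/3$. For $z\ge7/3$, the function $(z-5/6)/z^3$ is decreasing, and so
$$
F'(z)=\frac89c(z+1)-\frac94\cdot\frac{z-\gamma}{z^3}>\frac{80}{27}\cdot0.096-\frac94\cdot\frac{81}{686}>0 .
$$
Thus $F(z)>c/20$ for all $z\ge B$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:curve}]
Let $\ell=\log s$. For $j=1,2$ and $t\in[0,\ell]$, put
$$
k_j(t)=\frac{\sinh(j(\ell/2-t))}{j\cosh(j\ell/2)} .
$$
Then $k_j''=j^2k_j$ and $k_j'(0)=k_j'(\ell)=-1$. Integrating by parts twice, we get
$$
\int_0^\ell k_j(t)\cos\frac{m\pi t}\ell\,dt=\frac{1-(-1)^m}{j^2+(m\pi/\ell)^2}\qquad(m=0,1,2,\dots).
$$
So the cosine coefficients of $k_1-k_2$ are summable, positive for odd $m$, and zero for even $m$. Therefore
$$
k(t):=\frac{k_1(t)-k_2(t)}{k_1(0)-k_2(0)}=\sum_{m\text{ odd}}c_m\cos\frac{m\pi t}\ell,\qquad c_m>0,\quad\sum_mc_m=1 .
$$
Extend $k$ to $\R$ by this series, and note that $k(2\ell-t)=k(t)$. Let $r(t)$ have coordinates $\sqrt{c_m}\cos(m\pi t/\ell)$ and $\sqrt{c_m}\sin(m\pi t/\ell)$ for odd $m$. Then $\langle r(t),r(t+\log y)\rangle=k(\log y)$.

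For $1\le y\le s$ we have $k_1(\log y)=\frac{s/y-y}{s+1}$ and $k_2(\log y)=\frac{q/y^2-y^2}{2(q+1)}$. Substituting and factoring,
$$
\frac{1+k(\log y)}2=\frac{(s-y)^2}{(s-1)^2}\left[\frac1y+\frac{s+1}{2(s-1)}\Big(1-\frac1{y^2}\Big)\right].
$$
The square bracket is a concave quadratic in $1/y$ with maximum $(q+1)/(q-1)$. Hence $\theta(1+k(\log y))/2\le(s-y)^2/q$. The same bound holds for $s\le y\le q$, since $k(\log y)=k(\log(q/y))$ and $0\le s-q/y\le y-s$. The bound $\theta(1+k(\log y))/2\le\theta$ always holds, and for $y\ge q$ we have $e(y)=\theta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:high}]
Both parts are clear when the argument of $\mu$ is at least $2s$, as then $\mu=0$ and $e\le\theta<1$. For $1\le R<2s$, put $D=q-2s+R$, so that $0<D<q$. Then
\begin{equation}\label{eq:mu}
\mu(R)=\frac{2s-R}D,\qquad\mu(R)(R-1)=1-\frac{(s-R)^2}D,
\end{equation}
which gives (a). For (b), assume that $y_1\ge y_2$ and $R<2s$. Put $p=s-1$ and $y_0=1+p/q$.

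\emph{Case 1: $y_2\le y_0$}. With $A=s-y_1$, we prove the stronger inequality
\begin{equation}\label{eq:strong}
\mu(R)(y_1+y_2-2)<1-A^2/q .
\end{equation}
After multiplication by $D$, it reads
$$
(2s-R)\big(y_2-1-A^2/q\big)<y_1(R-y_1).
$$
If $A^2\ge p$, the left-hand side is non-positive and the right-hand side is positive. Suppose that $A^2<p$. As $2s-R\le s+A$, the left-hand side is at most
$$
\frac{(s+A)(p-A^2)}q\le\frac{sp-sA^2+|A|p}q\le\frac{sp+p^2/(4s)}q<1-\frac3{4s}.
$$
Also $y_1>s-\sqrt p\ge s/2$ and $R\ge\sqrt{y_1^2+2}$, so the right-hand side is at least
$$
\frac{2y_1}{y_1+\sqrt{y_1^2+2}}\ge1-\frac1{2y_1^2+1}\ge1-\frac1{3y_1}\ge1-\frac2{3s}.
$$
This proves~\eqref{eq:strong}.

\emph{Case 2: $y_2>y_0$}. Keep $R$ fixed and consider the affine function
$$
\Gamma(z)=1+\theta-\frac{2q-2s(z+1)+R^2-1}q-\mu(R)(z-1).
$$
Whenever $z_1^2+z_2^2+1=R^2$, we have
\begin{equation}\label{eq:Gamma}
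\Gamma(z_1+z_2-1)=\Big[1-\frac{(s-z_1)^2}q-\mu(R)(z_1+z_2-2)\Big]+\Big[\theta-\frac{(s-z_2)^2}q\Big].
\end{equation}
So it suffices to show that $\Gamma(z)>0$ for $z=y_1+y_2-1$. The slope of $\Gamma$ is
$$
\frac2s-\mu(R)=\frac{(s+2)R-4s}{sD}.
$$

Suppose first that the slope is non-negative. Take $z_2=y_0$, and take $z_1>y_1$ with $z_1^2+z_2^2+1=R^2$. Then $z_1+z_2-1\le z$. The first bracket in~\eqref{eq:Gamma} is positive by~\eqref{eq:strong}. The second is non-negative, since $(s-y_0)^2=p^2(1-1/q)^2\le p^2\frac{q-1}{q+1}=q\theta$. Hence $\Gamma(z)>0$.

Suppose now that the slope is negative, which forces $R<4$. By~\eqref{eq:mu} and the inequality $q\theta>p^2-2$,
$$
\Gamma(R)=\frac{q\theta-(p^2-2)}q+\frac{(s-R)^2(2s-R)}{qD}>\frac{(s-R)^2(2s-R)}{qD}\ge0 .
$$
This settles the case $z\le R$. If $z>R$, then $(R+1)^2<(y_1+y_2)^2\le2(R^2-1)$, so $R>3$. It follows that $0<4s-(s+2)R<s-6$. In particular, $s>6$ and $2s-R>s$. Moreover, $z-R<(\sqrt2-1)R-1<1$. Therefore
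$$
\Gamma(z)\ge\Gamma(R)-\frac{s-6}{sD}>\frac{(s-4)^2-(s-6)}{sD}>0 . \qedhere
$$
\end{proof}

\end{document}
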